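# The exact connectivity of tropical moduli spaces of curves

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $\Delta_{g,n}$ be the moduli space of stable tropical curves of genus $g\ge2$ with $n$ markings and volume one. We determine its connectivity exactly whenever $2n\ge g+3$. For $n\ge g+2$ it is $2g+n-4$. For smaller $n$, torsion makes it drop. We also prove a lower bound for all $(g,n)$. For fixed $n\ge3$, the connectivity tends to infinity along a set of genera of density one, but equals $2n$ for infinitely many genera.

## 1. Introduction

Write $\operatorname{conn}X$ for the largest $c$ such that $X$ is $c$-connected. For $g\ge2$, the previously known results are as follows.

- Chan, Galatius and Payne proved that $\Delta_{g,n}$ is $(n-5g+4)$-connected [CGP16, Theorem 1.3]. Chan [Ch] quotes the bound $n-3$ from a version of that paper, and proves that $\Delta_{2,n}$ is $n$-connected.
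- Allcock, Corey and Payne proved that $\Delta_{g,n}$ is simply connected, that $\Delta_{3,0}\simeq S^5$, and that $H_5(\Delta_{4,0};\mathbb Z)$ has 3-torsion [ACP].
- Rationally, $\widetilde H_i(\Delta_{g,n};\mathbb Q)=0$ for $i\le\max(2g-2,\,2g+n-4)$ [CGP22, Theorem 1.6]. See also Putman's account of Boggi's theorem [Pu]. These proofs use Hodge theory and do not control torsion.

None of these integral bounds grows with $g$. We replace them by an equality.

**Theorem A.** *Let $g\ge2$ and $2n\ge g+3$. Then*
$$
\operatorname{conn}\Delta_{g,n}=\begin{cases}2g+n-4&\text{if } n\ge g+2,\\ 2g-1&\text{if } n=g\text{ or }n=g+1,\\ 2\lfloor (g+n)/2\rfloor&\text{if } n\le g-1.\end{cases}
$$

The first case includes every $(g,n)$ for which the bound $n-5g+4$ has content, and improves that bound by $7g-8$.

To state a bound for all $(g,n)$, put
$$
\mu(0,n)=n-3,\qquad \mu(g,0)=g\ \ (g\ge2),\qquad \mu(g,n)=2g+n-2\ \ (g,n\ge1).
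$$
A *signature* for $(g,n)$ is a triple $(q,h,k)$, with $q>1$ a prime power, $h\ge0$ and $k\ge n$, such that
$$
g-1=q(h+k-1)-\sum_{i=1}^k q_i \tag{1}
$$
for some divisors $q_i<q$ of $q$ with $q_1=\dots=q_n=1$. Its *degree* is $d(h,k)=k+\mu(h,k)$. Let $\delta_p$ be the least degree of a signature with $q$ a power of $p$, or $\infty$ if there is none. Let $\delta=\min_p\delta_p$. Every signature satisfies
$$
g\ge(q-1)(n-1),\qquad d(h,k)\ge 2n-3. \tag{2}
$$

**Theorem B.** *Let $g\ge2$ and $n\ge0$. For every prime $p$,*
$$\widetilde H_i(\Delta_{g,n};\mathbb Z_{(p)})=0\quad\text{for } i\le\min(\mu(g,n)-2,\ \delta_p).$$
*Hence $\Delta_{g,n}$ is $\min(\mu(g,n)-2,\delta)$-connected. In particular:*

1. *If $n\le g+1$, then $\Delta_{g,n}$ is $(2n-3)$-connected.*
2. *If $(p-1)(n-1)>g$, then $\widetilde H_i(\Delta_{g,n};\mathbb Z_{(p)})=0$ for $i\le 2g+n-4$.*
3. *For fixed $n\ge0$ and $m$, the space $\Delta_{g,n}$ is $m$-connected for all but $O(x/\log x)$ genera $g\le x$.*

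Exceptional genera do exist. For each $n\ge3$, the bound $2n-3$ is within 3 of the best bound valid for all large $g$:

**Theorem C.** *Let $n\ge3$, let $p>n$ be a prime with $p\equiv1\pmod 4$, and let $g=n(p-1)+1$. Then $\operatorname{conn}\Delta_{g,n}=2n$, and $H_{2n+1}(\Delta_{g,n};\mathbb Z)$ has $p$-torsion.*

**Method.** Up to homotopy, the suspension of $\Delta_{g,n}$ is the quotient of a space $Y$ of graphs with level structure by a finite group. Sections 3 and 4 find the lowest homology of $Y$. Section 5 treats fixed sets, and Sections 6 and 7 pass to the quotient.

Several ideas have precedents. Cancelling cut vertices against bridges goes back to [CGV] and [CGP22], and vertex deletion is used in rational graph homology [Ž]. The triangle contraction in Section 4 was suggested by Goncharov's dihedral cobracket [Go]. Section 5 is a chain-level version, for arbitrary $p$-groups, of the reduction to "static orbigraphs" used for Euler characteristics in [CFGP].

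Beyond standard topology, we use three published facts.

- **(F1)** For $m\ge3$, the reduced integral homology of $\Delta_{0,m}$ is concentrated in degree $m-4$ [V].
- **(F2)** For $g\ge2$, the locus $\Delta^{w}_{g,n}$ of curves with a vertex of positive weight is contractible [CGP22, Theorem 1.1].
- **(F3)** For $g\ge2$, $\Delta_{g,n}$ is simply connected [ACP].

By (F3) and the Hurewicz theorem, connectivity can be read off from integral homology.

## 2. Decorated graphs

A *graph of type $(g,n)$* is a finite connected graph with first Betti number $g$ and $n$ labelled legs, in which every vertex has at least three flags. A *flag* is a half-edge or a leg. There are no vertex weights. These graphs form a category $\mathcal G_{g,n}$ whose morphisms are forest contractions followed by isomorphisms. Flipping a loop counts as a nontrivial automorphism.

A *cover* of $\mathcal G_{g,n}$ is a functor $S$ to finite sets that sends all morphisms to bijections, and such that $\operatorname{Aut}G$ acts freely on $S(G)$. Every graph contracts to a rose, so if one $S(G)$ is nonempty then all are.

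A *decorated graph* is a pair $(G,s)$ with $s\in S(G)$. It has no nontrivial automorphisms, and each contraction or expansion of it inherits a unique decoration. Let $C(S)$ be the free abelian group on isomorphism classes of decorated graphs. It is graded by the number of edges, and generators are oriented by ordering the edges. The differential is
$$\partial(G,s)=\sum_{e\text{ not a loop}}\pm(G/e,s/e).$$

We use two elementary principles.

**(P1)** If a bounded complex of free modules over a group ring has no homology below degree $d$, then neither does its complex of coinvariants.

**(P2)** Suppose a decorated graph admits $m\ge1$ expansions that can be performed independently. Give the span of the $2^m$ resulting graphs the differential that only undoes these expansions. This is a shifted tensor power of $\mathbb Z\xrightarrow{\cong}\mathbb Z$, so it is acyclic.

In our uses of (P2), the new edges are recognisable intrinsically. The $2^m$ graphs are then pairwise non-isomorphic, because the original decorated graph has no nontrivial automorphisms.

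### The space $Y$

For $g\ge2$, let $S_0(G)$ be the set of isomorphisms $(\mathbb Z/3)^g\to H_1(G;\mathbb Z/3)$. This is a cover. Indeed, an automorphism acting trivially on $H_1(G;\mathbb Z/3)$ acts trivially on $H_1(G;\mathbb Z)$ by Minkowski's lemma. By the Lefschetz formula its fixed set has Euler characteristic $1-g<0$. The fixed set is therefore connected and contains every cycle. It also contains every leg, so it is all of $G$.

Let $Y$ be the one-point compactification of the space of metric graphs decorated by $S_0$. It is a finite pointed CW complex, with one cell $(0,\infty)^{E(G)}$ for each decorated graph. A point goes to the base point when a cycle shrinks to zero or an edge becomes infinite. The reduced cellular chain complex of $Y$ is $C(S_0)$.

The group $\Gamma=GL_g(\mathbb Z/3)$ acts on $Y$. Subdividing along the hyperplanes where two edges have equal length makes $Y$ a $\Gamma$-CW complex. The quotient $Y/\Gamma$ is the one-point compactification of $(\Delta_{g,n}\setminus\Delta^w_{g,n})\times(0,\infty)$, which is $\Sigma(\Delta_{g,n}/\Delta_{g,n}^w)$. By (F2),
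$$
\widetilde H_i(Y/\Gamma)\cong\widetilde H_{i-1}(\Delta_{g,n}). \tag{3}
$$

## 3. Integral vanishing for covers

**Proposition 1.** *For every cover $S$ of $\mathcal G_{g,n}$, we have $H_i(C(S))=0$ for $i<\mu(g,n)$.*

*Proof.* Every graph has at least $g$ edges. This settles the cases $n=0$ and $(g,n)=(1,1)$. If $g=0$, the category has a terminal object, so $S$ is constant. Then $C(S)$ is a sum of copies of the augmented chain complex of $\Delta_{0,n}$, shifted by one, and (F1) applies.

In the remaining cases we induct on $g$. Let $v$ be the vertex carrying leg 1. The *branches* of $G$ are the components of the space obtained by removing $v$ and leg 1. Any other leg at $v$ counts as a branch. Contraction never decreases the number of branches, so the graphs with at least two branches span a subcomplex $Z$.

*Step 1: $Z$ is acyclic.* Consider the blocks of $G$ that contain a cycle, loops included. There is at least one. The *root* of such a block $\beta$ is its vertex nearest to $v$. Call an edge a *stem* if, for some $\beta$, one of its halves is the only flag outside $\beta$ at the root of $\beta$. Stems are bridges.

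Contracting an edge does not change which other edges are bridges. Filter $Z$ by the number of non-bridges. The graded differential then contracts only bridges. Contracting a bridge neither creates nor destroys other stems, since all valences are at least three. Filter again by the number of non-stems. Now the differential contracts only stems, and the complex splits according to the stemless decorated graph obtained by contracting them all.

Let $G\in Z$ be stemless. The root of each $\beta$ has at least two flags outside $\beta$. Otherwise the unique such flag would be half of a stem, or would be leg 1, and in the latter case $G$ would have only one branch. So $\beta$ can be pulled off its root onto a new stem.

These expansions preserve the number of branches. They are independent, because each root has a flag outside all the blocks rooted there. They produce exactly the graphs in the summand of $G$. By (P2), $Z$ is acyclic.

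*Step 2: the quotient $U=C(S)/Z$.* In a graph with one branch, $v$ carries no loop and no other leg. Let $k\ge2$ be the number of edges at $v$. Contracting one of them either gives a graph in $Z$ or increases $k$. Filter $U$ by $k$.

Order the edges at $v$, delete $v$ and leg 1, and regard these edges as legs. This gives an arbitrary graph $G'$ of type $(g-k+1,\,n-1+k)$, and $S'(G')=S(G)$ defines a cover. The $k$th graded piece of $U$ is the complex of coinvariants of $C(S')$, shifted up by $k$, under the symmetric group $\mathfrak S_k$. This group permutes the basis freely up to sign. By induction and (P1), the piece has no homology below degree
$$k+2(g-k+1)+(n-1+k)-3=2g+n-2.\qquad\square$$

## 4. Sharpness of the vanishing range

**Proposition 2.** *Let $n\ge\max(g+2,3)$. There is an $\mathbb F_2$-valued function $\theta$ on isomorphism classes of graphs of type $(g,n)$ with the following property. For every nonempty cover $S$, the map $(G,s)\mapsto\theta(G)$ induces a surjection $H_{\mu(g,n)}(C(S))\to\mathbb F_2$.*

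### 4.1. Cycles from planar trees

Fix a cyclic order on $m\ge3$ legs. The trees that are planar for this order form an $(m-4)$-sphere in $\Delta_{0,m}$, dual to the boundary of the associahedron. So a signed sum of the planar trivalent trees is a cycle. For $g=0$ this proves Proposition 2: let $\theta$ be the indicator function of one such tree.

Now let $g\ge1$. Cyclically order the legs $2,\dots,n$ together with $g+1$ extra legs. For a planar trivalent tree $T$ with these legs, form $G_T$ by joining the extra legs to a new vertex $v$ carrying leg 1. It has $2g+n-2$ edges.

The piece $k=g+1$ of $U$ is a subcomplex. Hence any sheet of the constant cover $S'$ gives a cycle $\sum_T\pm G_T$ in $U$. Since $Z$ is acyclic, this lifts to a cycle
$$
z=\sum_T\pm G_T+(\text{a chain in }Z)\ \in C(S). \tag{4}
$$

**Remark 3.** Let $g=1$. Take the legs $2,\dots,n$ in order, followed by the two extra legs. Exactly one $G_T$ is an $n$-gon, and its legs are in the order $1,\dots,n$. No graph in $Z$ is an $n$-gon. So, for any decoration of this $n$-gon, there is a cycle containing it with coefficient $\pm1$ and containing no other decorated $n$-gon.

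### 4.2. Contracting triangles

Consider graphs of genus $g\ge1$ with $g+2$ *unlabelled* legs. Call one *admissible* if:

- all valences are at least three;
- no vertex carries two legs; and
- the topological graph without its legs has no cut vertex.

Admissible graphs have no loops. If a graph with all valences at least three is inadmissible, then so are its contractions. Indeed, a cut vertex can disappear only by contracting a pendant edge, whose end carries at least two legs.

Let $Q_g$ be the $\mathbb F_2$-vector space on isomorphism classes $[G]$ of admissible graphs. Set $[G]=0$ for all other graphs. Then $\partial[G]=\sum_e[G/e]$ is a differential. The complex $Q_1=\mathbb F_2$ is spanned by the triangle.

An *ear* is a vertex with one leg and exactly two edges. In an admissible graph, the two neighbours of an ear are distinct. For $g\ge2$, define $\Theta\colon Q_g\to Q_{g-1}$, of degree $-3$, by
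$$\Theta[G]=\sum_{(x,e)}[(G-x)/e].$$
Here $x$ runs over the ears of $G$, and $e$ runs over the edges joining the two neighbours of $x$. The graph $G-x$ is obtained by deleting $x$, its leg and its two edges.

**Lemma 4.** $\Theta\partial=\partial\Theta$.

*Proof.* Let $G$ be admissible. A vertex formed by a contraction has valence at least four, so the ears of $G/f$ are the ears of $G$ not on $f$. Fix an ear $x$ with neighbours $a,b$, and put $K=G-x$.

The contribution of $x$ to $\Theta\partial[G]$ is a sum of terms $[H]$ with $H=K/\{f,e\}$. It runs over ordered pairs $(f,e)$ of edges of $K$ such that $G/f$ is admissible and $e$ joins the distinct images of $a$ and $b$ in $K/f$. Only admissible $H$ matter. For these we claim:

$(*)$ *$G/f$ is admissible if and only if neither $a$ nor $b$ is an ear of $G$ lying off $f$.*

Indeed, $H$ is obtained from $G/f$ by collapsing the triangle $xab$ and dropping a leg. So $G/f$ has no vertex with two legs and no cut vertex off the triangle, and the complement of the triangle is connected and nonempty. Thus $G/f$ is admissible exactly when this complement is attached to both $a$ and $b$. This proves $(*)$.

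There are two kinds of pairs.

*(i) The edge $e$ already joins $a$ and $b$ in $G$.* Neither $a$ nor $b$ is an ear, since the other would be a cut vertex. By $(*)$, the pairs with this $e$ contribute $\sum_f[(K/e)/f]$, summed over the non-loop edges of $K/e$.

If all valences of $K/e$ are at least three, this sum is $\partial[K/e]$. Otherwise the merged vertex is bivalent and has no leg. Only its two edges can contribute, and they give isomorphic graphs, so the sum is $0=\partial[K/e]$. Summing over $x$ and $e$, the pairs of this kind give $\partial\Theta[G]$.

*(ii) The edges $e,f$ form a path $a-c-b$ in $K$.* Such a path gives two ordered pairs with the same $H$. If neither $a$ nor $b$ is an ear, both occur by $(*)$, and they cancel. If both are ears, then $H$ is inadmissible.

Suppose exactly one is an ear, say $b$. Then exactly one of the two pairs occurs. The graph $H$ is obtained by collapsing the 4-cycle $x,b,c,a$ and dropping one of the two legs at $x$ and $b$. Since $H$ is admissible, $c$ is not an ear. The ear $b$, with the path $c-a-x$ between its neighbours, therefore contributes a term of the same sort. It is the same $[H]$, because legs are unlabelled. These terms cancel in pairs. $\square$

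### 4.3. Proof of Proposition 2 for $g\ge1$

First let $n=g+2$. Forget the labels and put
$$\theta(G)=\Theta^{g-1}[G]\in Q_1=\mathbb F_2.$$
By Lemma 4 this is a cocycle on $C(S)$, of degree $3g=\mu(g,n)$. It vanishes on $Z$. We evaluate it on a cycle (4).

Record a cyclic order as a cyclic word $w$, writing $\mathsf L$ for each of the legs $2,\dots,n$ and $\mathsf E$ for each extra leg. Put $\langle w\rangle=\sum_T[G_T]\in Q_g$. The graph $G_T$ is admissible exactly when no vertex of $T$ carries two $\mathsf L$'s.

Let $g\ge2$. Every cycle of $G_T$ passes through $v$, which is not an ear. So the terms of $\Theta[G_T]$ correspond to the subtrees of $T$ of the forms
$$(\mathsf{LE})\mathsf E,\qquad(\mathsf{EL})\mathsf E,\qquad\mathsf E(\mathsf{LE}),\qquad\mathsf E(\mathsf{EL}).$$
Each term replaces the subtree by a single $\mathsf E$. After summing over $T$, the middle two forms cancel. Hence $\Theta\langle w\rangle=\sum\langle w'\rangle$, summed over all ways of replacing a consecutive $\mathsf{LEE}$ or $\mathsf{EEL}$ in $w$ by $\mathsf E$.

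Let $u_g=\mathsf L^{g+1}\mathsf E^{g+1}$ and $w_g=\mathsf L^g\mathsf E\mathsf L\mathsf E^g$. For $g\ge2$ this rule gives
$$\Theta\langle u_g\rangle=2\langle u_{g-1}\rangle=0,\qquad \Theta\langle w_g\rangle=\langle w_{g-1}\rangle+\langle u_{g-1}\rangle .$$
There are two planar trivalent trees with four legs. Exactly one gives a triangle for $u_1$, and both do for $w_1$. So $\langle u_1\rangle=1$ and $\langle w_1\rangle=0$. It follows that $\Theta^{g-1}\langle w_g\rangle=1$ for all $g\ge2$. Thus $\theta(z)=1$ for the word $w_g$ if $g\ge2$, and for the word $u_1$ if $g=1$.

Now let $n>g+2$. If legs $n-1$ and $n$ share a trivalent vertex of $G$, let $\rho G$ be obtained by deleting that vertex and both legs, and turning its edge into leg $n-1$. Otherwise put $\rho G=0$. Contraction never creates a trivalent vertex, so $\rho$ commutes with $\partial$ on undecorated graphs mod 2. It also preserves the number of branches.

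Define $\theta$ inductively by $\theta(G)=\theta(\rho G)$. This is again a cocycle vanishing on $Z$. If leg $n$ is placed next to leg $n-1$ in the cyclic order, then $\rho$ carries $\sum_TG_T$ to the corresponding sum with $n-1$ legs. So $\theta(z)=1$ for a suitable order. $\square$

## 5. Fixed sets

From now on $g\ge2$. Let $P\le\Gamma$ be a nontrivial $p$-group.

If $P$ fixes the isomorphism class of a decorated graph $(G,s)$, then $P$ acts faithfully on $G$, fixing the legs. Insert a bivalent vertex at the midpoint of each edge that is flipped by some element of $P$. Call the result a *$P$-graph*.

The space $Y^P$ has one cell $(0,\infty)^{E(G)/P}$ for each $P$-graph. Its cellular differential is the signed sum of the contractions of those edge orbits that are forests.

Write $P_v$ and $P_e$ for stabilisers. A flag at $v$ is *fixed* if $P_v$ fixes it. Midpoints have no fixed flags, so every vertex with a fixed flag has valence at least three. An edge is *neutral* if both its halves are fixed. A vertex $v$ is:

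- *plain* if all its flags are fixed;
- *tame* if its flags consist of one nontrivial $P_v$-orbit and at most one fixed flag, the latter being a leg or half of a non-neutral edge;
- *wild* otherwise.

### 5.1. Wild vertices cancel

**Lemma 5.** *Let $G\to G'$ contract one orbit of edges. Let $v$ be a vertex of $G'$ whose preimage $T$ is not a point.*

1. *If $v$ is plain, then $T$ is a single neutral edge with plain ends.*
2. *Suppose the flags of $v$ consist of one nontrivial orbit and at most one fixed flag. Then $T$ is a star with at least two edges, all non-neutral. Outside $T$, its centre carries only the fixed flag of $v$, if there is one, and each outer vertex $u$ carries a single nontrivial $P_u$-orbit. In particular, the non-fixed flags at $v$ are also non-fixed in $G$.*

*Proof.* The group $P_v$ acts on the tree $T$ without inversions, so it fixes a vertex $c$. It is transitive on the edges of $T$, so $T$ is a star centred at $c$. Each outer vertex has a fixed flag in $T$, and hence carries at least two flags of $v$.

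If $T$ has one edge, the same holds for $c$. The flags of $v$ then split into two invariant sets of size at least two, which is impossible in case 2. If $T$ has several edges, the flags carried by its outer vertices are non-fixed at $v$. This is impossible in case 1, and in case 2 these flags form the whole nontrivial orbit. Both statements follow. $\square$

**Lemma 6.** *The $P$-graphs with a wild vertex span an acyclic subcomplex of the reduced cellular chain complex of $Y^P$.*

*Proof.* Let $B_j$ be spanned by the $P$-graphs having a wild vertex $v$ with $|P_v|\ge j$.

*Each $B_j$ is a subcomplex.* Let $G\to G'$ contract one orbit, with $G'\notin B_j$. Let $u$ be a vertex of $G$ with $|P_u|\ge j$. Its image $v$ is plain or tame. If $v$ is plain, then so is $u$ by Lemma 5.

Suppose $v$ is tame. If $u$ is an outer vertex of a star, then it is tame. Otherwise $u$ has one nontrivial orbit and the same fixed flag as $v$, if any. If that flag is half of an edge, the other half is non-fixed at a vertex of $G'$ with larger stabiliser. That vertex is tame, so by Lemma 5 this half is non-fixed in $G$ too. Hence $u$ is tame. Thus $G\notin B_j$.

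*Each $B_j/B_{j+1}$ is acyclic.* Call an edge *level* if it is neutral and $|P_e|=j$. Contraction only enlarges vertex stabilisers, so non-level edges stay non-level. Conversely, suppose a level edge becomes non-neutral in some $G'\notin B_{j+1}$. Then one of its halves is non-fixed at a vertex whose stabiliser has order greater than $j$. That vertex is tame, contradicting Lemma 5(2). So we may filter $B_j/B_{j+1}$ by the number of orbits of non-level edges. The graded differential contracts only level edges.

A *stalk* is a level edge with an endpoint whose other flags form a single nontrivial orbit. That endpoint has no other half of a level edge. So the stalks form a forest, and contracting other level edges does not destroy a stalk. By Lemma 5(2), such a contraction does not create one either.

Filter again by the number of orbits of non-stalks. Now the differential contracts only stalks, and the complex splits over the stalkless $P$-graphs $G$ in $B_j\setminus B_{j+1}$.

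Fix such a $G$. Consider the pairs $(v,O)$, where $v$ is wild, $|P_v|=j$, and $O$ is a nontrivial orbit of flags at $v$. At least one pair exists. There are at least two flags at $v$ outside $O$, since otherwise $v$ would be tame or the end of a stalk. So $O$ can be pulled off $v$ onto a new stalk, $P$-equivariantly. This gives one expansion for each $P$-orbit of pairs.

If $v$ has at least three orbits of flags, its expansions are independent. Otherwise $v$ has exactly two orbits, both nontrivial; its two expansions then coincide, and we count them once. None of these expansions affects the vertices with larger stabiliser. They produce exactly the graphs in the summand of $G$, which is therefore acyclic by (P2). $\square$

### 5.2. Graphs without wild vertices

Let $G$ be a $P$-graph without wild vertices. In $G/P$, the image of a plain vertex has the same valence as in $G$. The image of a tame vertex has one *lower* flag, coming from its nontrivial orbit, and at most one *upper* flag, coming from its fixed flag.

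An upper flag is either a leg or is joined to a lower flag at a vertex with strictly larger stabiliser. So the images of the tame vertices form disjoint paths, which we call *tails*. Each tail has one remaining lower flag at its bottom, and at most one leg, at its top. Since $G/P$ is connected, there are two possibilities.

- The bottoms of two tails are joined by a *central edge*, and this is all of $G/P$. We say that $G$ has *shape* $(0,2)$.
- Every bottom is joined to a plain vertex. Replacing each tail and its bottom edge by a leg gives a connected graph, the *core*. If the core has genus $h$ and there are $k$ tails, we say that $G$ has *shape* $(h,k)$.

In the second case, all points over the core have conjugate stabilisers. These are proper subgroups, since otherwise there would be no tails and $P$ would act trivially. So in both cases the $n$ legs of $G$ lie at the tops of $n$ distinct tails.

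Let $q>1$ be the size of an orbit over the core or the central edge. Let $q_i$ be the size of the orbit over the top of the $i$th tail. Then $q$ is a power of $p$, each $q_i$ is a proper divisor of $q$, and $q_i=1$ for the tails with legs. In computing $\chi(G)$, each non-top vertex of a tail cancels against its upper edge. This gives
$$1-g=q(1-h)+\sum_{i=1}^k(q_i-q).$$
So $(q,h,k)$ is a signature. We also note that
$$
q=p\ \text{ implies }\ |P|=p. \tag{5}
$$
Indeed, the stabiliser of a point over the core or central edge then has index $p$, so it is normal. It is therefore contained in every stabiliser, and is trivial by faithfulness.

By Lemma 5, a contraction between graphs without wild vertices contracts either an edge of the core or an edge inside a tail. It therefore preserves the shape. Let $D_{h,k}$ be the complex spanned by the graphs of shape $(h,k)$, modulo graphs with wild vertices. Lemma 6 gives
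$$
\widetilde H_*(Y^P)\cong\bigoplus_{h,k}H_*(D_{h,k}), \tag{6}
$$
equivariantly for the normaliser $N(P)$.

**Proposition 7.** *$H_i(D_{h,k})=0$ for $i<d(h,k)$. Hence $\widetilde H_i(Y^P)=0$ for $i<\delta_p$.*

*Proof.* For the shapes $(0,2)$ and $(h,0)$, every cell has dimension at least $d(h,k)$. For the other shapes, filter by the number $t\ge k$ of edges of $G/P$ outside the core. The graded differential contracts only core edges.

Fix $t$. For $K\in\mathcal G_{h,k}$, let $S(K)$ be the set of isomorphism classes of these $P$-graphs equipped with an identification of the core with $K$. We require the tail carrying leg $i\le n$ to correspond to leg $i$ of $K$.

The flags at a plain vertex are fixed by its stabiliser and map bijectively to the flags at its image. So forest contractions and expansions of $K$ lift uniquely, and $S$ is a functor sending morphisms to bijections. An automorphism of $K$ fixing an element of $S(K)$ is induced by an automorphism of a decorated graph, so it is trivial. Thus $S$ is a cover.

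For the same reason $\mathfrak S_{k-n}$, relabelling the remaining tails, permutes the basis of $C(S)$ freely up to sign. The graded piece is the complex of coinvariants of $C(S)$, shifted up by $t$. Apply Proposition 1 and (P1). $\square$

If $|P|=p$, each tail is a single vertex, so $t=k$. The proof then shows:
$$
\text{if } |P|=p,\ k\ge3\text{ and }k\le n+1,\text{ then } D_{h,k}\text{ is }C(S)\text{ shifted up by }k. \tag{7}
$$

## 6. Orbits and homotopy orbits

In this section, $\Gamma$ is any finite group and $X$ is a finite pointed $\Gamma$-CW complex. Put $X_{h\Gamma}=E\Gamma_+\wedge_\Gamma X$. Let $R_i^\Gamma(X)$ be the reduced $\mathbb Z_{(p)}$-homology of the mapping cone of $X_{h\Gamma}\to X/\Gamma$. It takes cofibre sequences to long exact sequences, and satisfies $R^\Gamma_*(\Gamma_+\wedge_NX')=R^N_*(X')$ for subgroups $N$.

**Lemma 8.** *Suppose $\widetilde H_i(X^P)=0$ for all $i<d$ and all nontrivial $p$-subgroups $P$, where $d\le\infty$.*

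1. *Then $R_i^\Gamma(X)=0$ for $i\le d+1$.*
2. *If moreover $d<\infty$ and $X^P$ is acyclic for all $p$-subgroups with $|P|>p$, then*
$$R^\Gamma_{d+2}(X)\cong\bigoplus_{(P)}\big(\widetilde H_d(X^P)\otimes P\big)_{N(P)},$$
*where the sum is over conjugacy classes of subgroups of order $p$.*

*Proof.* We begin with a special case. Let $X'$ be an $N$-complex on which a normal $p$-subgroup $P$ acts trivially. Assume that $\widetilde H_i(X')=0$ for $i<d$ and that $R^{N/P}_*(X')=0$.

Then $R_*^N(X')$ is the $p$-local homology of the cone of $X'_{hN}\to X'_{h(N/P)}$. The relative Serre spectral sequence has
$$E^2_{a,b+1}=\widetilde H_a^{N/P}(X';H_b(P))\qquad(b\ge1),$$
where the right side is Borel homology, and no other terms. These groups vanish for $a<d$. Hence
$$
R_i^N(X')=0\ \ (i\le d+1),\qquad R^N_{d+2}(X')=\big(\widetilde H_d(X')\otimes H_1(P)\big)_N. \tag{8}
$$

(1) By transfer to a Sylow subgroup, we may assume that $\Gamma$ is a $p$-group. Filter $X$ by orbit types. The subquotients are $\Gamma_+\wedge_{N(P)}X_P$, where
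$$X_P=X^P\Big/\bigcup_{P'\supsetneq P}X^{P'}.$$
The group $N(P)/P$ acts freely on $X_P$ away from the base point, so $R_*^{N(P)/P}(X_P)=0$. In particular $P=1$ contributes nothing. For $P\ne1$, every intersection of the sets $X^{P'}$ is again such a set. Mayer–Vietoris therefore gives $\widetilde H_i(X_P)=0$ for $i<d$. Apply (8).

(2) Consider the $\Gamma$-map $\bigvee_{|P|=p}X^P\to X$. For a nontrivial $p$-subgroup $P'$, the $P'$-fixed set of the source is the wedge of the spaces $X^{PP'}$ with $P$ normalised by $P'$. All of these are acyclic, except possibly the one with $P=P'$. So the map is a homology isomorphism on $P'$-fixed sets. By part (1) with $d=\infty$, applied to its cone, it induces an isomorphism on $R^\Gamma_*$.

Thus $R_*^\Gamma(X)=\bigoplus_{(P)}R_*^{N(P)}(X^P)$. Part (1) also gives $R_*^{N(P)/P}(X^P)=0$, so (8) applies to each summand. $\square$

## 7. Proofs of the theorems

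Return to $Y$ and $\Gamma=GL_g(\mathbb Z/3)$. Write $\mu=\mu(g,n)$ and $R_i=R_i^\Gamma(Y)$. By (3), there is an exact sequence with $\mathbb Z_{(p)}$-coefficients
$$
R_{i+1}\to\widetilde H_i(Y_{h\Gamma})\to\widetilde H_{i-1}(\Delta_{g,n})\to R_i\to\widetilde H_{i-1}(Y_{h\Gamma}). \tag{9}
$$
By Proposition 1,
$$
\widetilde H_i(Y_{h\Gamma})=0\ \ (i<\mu),\qquad \widetilde H_\mu(Y_{h\Gamma})=\widetilde H_\mu(Y)_\Gamma. \tag{10}
$$

### Proof of Theorem B

Proposition 7 and Lemma 8(1) give $R_i=0$ for $i\le\delta_p+1$. With (9) and (10), this proves the vanishing statement. The connectivity statement follows from (F3). Items 1 and 2 follow from the inequalities (2).

For item 3, we count the genera $g\le x$ that have a signature of degree at most $m$. For such signatures, $h$ and $k$ are bounded in terms of $m$. By (1),
$$\frac{g-1}{q}=h-1+\sum_{i=1}^k\Big(1-\frac{q_i}{q}\Big).$$
Each $q/q_i$ is an integer at least 2, so a positive value of the right side is at least $1/6$. Hence $q\le6x$.

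Each prime $q$ gives boundedly many genera, for a total of $O(x/\log x)$. There are $O(\sqrt x)$ higher prime powers $q\le 6x$, and each gives $(\log x)^{O(1)}$ genera. Finally, $\mu(g,n)\to\infty$ with $g$. $\square$

### Proof of Theorem A

*The case $n\ge g+2$.* By (2) there are no signatures. Theorem B shows that $\Delta_{g,n}$ is $(2g+n-4)$-connected. Moreover $R_*=0$. Taking $p=2$ in (9) and (10), we get
$$H_{2g+n-3}(\Delta_{g,n};\mathbb Z_{(2)})\cong\widetilde H_\mu(Y;\mathbb Z_{(2)})_\Gamma.$$
The surjection $\theta$ of Proposition 2 ignores decorations, so it is $\Gamma$-invariant. Hence this group is nonzero.

*The case $(g+3)/2\le n\le g+1$.* Here $n\ge3$ and $g<2(n-1)$. By (2), every signature has $q=2$, and (1) becomes $g=2h+k-1$. The degree is $g+k-1$ if $h\ge1$, and $2g-1$ if $h=0$.

The degree is least for the smallest permitted $k$, which is the element of $\{n,n+1\}$ congruent to $g+1$ mod 2. Fix this $(h,k)$. We obtain
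$$\delta=2g-1\ \text{ if } n\in\{g,g+1\},\qquad \delta=2\lfloor(g+n)/2\rfloor\ \text{ if } n\le g-1.$$
The cases $n=g$ and $n\le g-1$ force $g\ge3$ and $g\ge5$ respectively. It follows in every case that $\delta\le\mu-2$. So $\Delta_{g,n}$ is $\delta$-connected by Theorem B. By (9) and (10), it remains to show that $R_{\delta+2}\ne0$ for $p=2$.

By (5) and (6), $Y^P$ is acyclic for every 2-subgroup with $|P|>2$. So Lemma 8(2) applies with $d=\delta$.

Take two copies of a graph of type $(h,k)$. For each $i\le k$, join the two copies of leg $i$ to a new vertex. Attach leg $i$ there if $i\le n$, and otherwise regard the new vertex as a midpoint. The result has genus $2h+k-1=g$. After choosing a decoration, the exchange of the two copies defines a subgroup $P\le\Gamma$ of order 2, and we have a $P$-graph of shape $(h,k)$.

Thus the cover $S$ in (7) is nonempty. From $2k\ge g+3=2h+k+2$ we get $k\ge h+2$. So Proposition 2, with (6) and (7), gives a surjection $\widetilde H_\delta(Y^P)\to\mathbb F_2$. It depends only on the labelled core, so it is $N(P)$-invariant. Hence $(\widetilde H_\delta(Y^P)\otimes P)_{N(P)}\ne0$, and $R_{\delta+2}\ne0$. $\square$

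### Proof of Theorem C

Equation (1) reads
$$np=q(h+k-1)-\sum_{i>n}q_i.$$
The triple $(p,1,n)$ is a signature of degree $2n$. A signature of smaller degree would have $h=0$ and $k\in\{n,n+1\}$. Neither is possible:

- If $k=n$, then $np=q(n-1)$. So $n-1$ divides $p$, although $2\le n-1<p$.
- If $k=n+1$, then $q_{n+1}=n(q-p)$. So $n$, $q$ and $q-p$ are powers of one prime $\ell\le n<p$. This forces $q-p=1$. But $p+1>2$ is congruent to 2 mod 4, so it is not a prime power.

Therefore $\delta=2n$. Also $2n+2<\mu$. So $\Delta_{g,n}$ is $2n$-connected, and (9) and (10) give
$$H_{2n+1}(\Delta_{g,n};\mathbb Z_{(p)})\cong R_{2n+2}.$$

If $q$ is a power of $p$, then $q(n-1)\le np$ forces $q=p$. By (5) and (6), Lemma 8(2) applies with $d=2n$. In particular $R_{2n+2}$ is killed by $p$. It remains to show that it is nonzero.

Take the connected $p$-fold covering of the $n$-gon. For each $i$, join the $p$ points over its $i$th vertex to a new vertex carrying leg $i$. This graph has genus $n(p-1)+1=g$. After choosing a decoration, the deck group becomes a subgroup $P\le\Gamma$ of order $p$, and we have a $P$-graph $G_0$ of shape $(1,n)$.

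Consider any basis element $G$ of $D_{1,n}$ whose core is the $n$-gon with legs in the order $1,\dots,n$. Orient all these cells by one fixed ordering of the edges of their common labelled quotient. The group $P$ acts freely over the core. Let $\sigma_G\in P$ be the monodromy around the core in the direction $1,2,\dots,n$.

Define $\lambda\colon D_{1,n}\otimes P\to\mathbb Z/p$ by
$$\lambda(G\otimes\sigma_G^{\,a})=a\quad\text{if }\sigma_G\ne1,$$
and by zero on all other basis elements. An element of $N(P)$ preserves the labelled quotient and conjugates the monodromy. So $\lambda$ is $N(P)$-invariant.

The top degree of $D_{1,n}$ is $2n$, so $\lambda$ induces a map on $H_{2n}(D_{1,n})\otimes P$. By (7) and Remark 3, some cycle contains $G_0$ with coefficient $\pm1$ and contains no other graph whose core is an $n$-gon. Since $\sigma_{G_0}\ne1$, the induced map is nonzero. By (6) and Lemma 8(2), $R_{2n+2}\ne0$. $\square$
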